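# Semiampleness of twisted relative pluricanonical bundles and of their direct images

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $f:X\to Y$ be a fibration of projective manifolds and $L$ a semiample line bundle on $X$. Assuming a good minimal model on the generic fibre, we prove that for every $m\ge2$ the vector bundle $f_*(mK_{X/Y}+L)$ is semiample over the smooth locus of $f$. Thus Viehweg's weak positivity theorem holds there with no ample twist, and the $m$-Bergman kernel metric is equivalent there to a metric given by global sections. We also prove that the relative log canonical divisor of a locally stable family of good minimal models has no stable base point on any klt fibre.*

## §0 Introduction

Let $f:X\to Y$ be a surjective morphism with connected fibres between complex projective manifolds, and let $Y_0\subset Y$ be its set of regular values. The proof of Kawamata's subadjunction theorem by Berndtsson and Păun [6] rests on a positivity theorem: if $L$ is semipositive, the fibrewise $m$-Bergman kernels define a metric with positive curvature current on $mK_{X/Y}+L$, unless they vanish identically. Its algebraic counterpart is Viehweg's weak positivity of the direct image [33], [34].

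Neither statement produces holomorphic sections until a small ample class is added. It is natural to ask whether this loss is necessary. For $f_*K_{X/Y}$ this was a question of Fujita, and Catanese and Dettweiler [10] showed that the loss cannot be avoided. For Calabi–Yau fibres it is the b-semiampleness conjecture, proved by Bakker, Filipazzi, Mauri and Tsimerman [4]. Here we treat every $m\geq 2$ and fibres of every nonnegative Kodaira dimension.

Let $E$ be a vector bundle on a normal variety $Y$. We view sections of $S^kE$ as functions on the total space of $E^*$. We say that $E$ is *semiample at $y$* if for each nonzero $\xi\in E_y^*$ there are $k\geq1$ and $\sigma\in H^0(Y,S^kE)$ with $\sigma(\xi)\ne0$. Equivalently, $\mathcal O_{\mathbb P(E)}(1)$ has no stable base point over $y$. For a torsion free sheaf which is locally free near $y$, we use the reflexive hull of $S^k$.

We work under the following assumptions.

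a) $m\ge2$, and $L$ is a semiample line bundle on $X$, possibly trivial.

b) If $\ell L$ is free and $G\in|\ell L|$ is general, the geometric generic fibre of $(X,\frac1{m\ell}G)\to Y$ has a good minimal model.

**0.1 Main Theorem.** *Under the assumptions a) and b), the sheaf $f_*(mK_{X/Y}+L)$ is semiample at every point of $Y_0$.*

Suppose that the direct image is nonzero. Then b) holds by [8] when $L$ or $mK_X+L$ is big on the general fibre. By the non-vanishing and abundance theorems of the recent preprint [28], together with [18], it always holds. We keep b) as a hypothesis and do not use [28].

**0.2 Corollary.** *Assume a) and b), and put $P=mK_{X/Y}+L$.*

(i) *Let $\varphi_m$ be the $m$-Bergman kernel metric on $P$ defined by a smooth metric on $L$. There are $k\ge1$ and $u_1,\dots,u_N\in H^0(X,kP)$ such that, locally on $f^{-1}(Y_0)$,*
$$\varphi_m=\frac1k\log\sum_j|u_j|^2+O(1).$$

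(ii) *For $y\in Y_0$, the stable base locus of $P$ meets $X_y$ exactly in the stable base locus of $P|_{X_y}$.*

(iii) *If $f$ is smooth, the ring $\bigoplus_kH^0(X,kP)$ is finitely generated.*

The Main Theorem is deduced from the next statement, which also covers singular fibres. Locally stable families are recalled in 1.2.

**0.3 Theorem.** *Let $f:(X,\Delta)\to Y$ be a locally stable fibration over a projective manifold, with klt general fibre, such that $D=K_{X/Y}+\Delta$ is $f$-semiample. Let $P$ be a Weil divisor with $P\sim_{\mathbb Q}mD$ for a rational number $m>1$. Then $f_*\mathcal O_X(P)$ is a vector bundle, semiample at every $y$ for which $(X_y,\Delta_y)$ is klt. In particular, the stable base locus of $D$ meets no klt fibre.*

The hypotheses are needed.

- The examples of [10] have $m=1$ and a flat summand with infinite monodromy, so they are semiample at no point.
- Keel [22] showed that the relative canonical bundle of a family of stable curves need not be semiample. So the klt condition cannot be dropped.
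- It is not enough that $L$ be semipositive: take a product family and pull back a non-torsion flat line bundle from $Y$.

Shokurov conjectured that the moduli part of a general fibration is semiample. This is false in general [3]; see [12] for perturbed versions. Theorem 0.3 shows that for families of good minimal models the failure is confined to the non-klt fibres.

Among earlier results, Kawamata [21] bounded the Kodaira dimension of the determinant of the direct image by the variation, and Fujino [14] proved nefness after semistable reduction. Kovács and Patakfalvi [26] proved bigness for generically klt stable families of maximal variation. More recently, Jiang [20] proved weak positivity for families of klt good minimal models, and Fu and Xiao [13] obtained curvature estimates, bigness, and a dichotomy between ample and flat over curves. When $D$ is trivial on the fibres, 0.3 is contained in [4], which is an essential input here.

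The proof of 0.3 goes as follows. By [4], near any given fibre the relative canonical model is a family of stable pairs. The boundary depends on the fibre, but comparison with stable limits still gives a global fibration $\rho:Y\to\overline Y$ whose fibres are the flat directions (§2). The map $s\mapsto s^k$ shows that the *dual* of $f_*\mathcal O(P)$ is semiample over $\overline Y$, and resultants transfer this to the bundle itself (1.3). The $L^2$ metrics of [5] and [31] then show that the klt locus is a union of fibres of $\rho$, and that over it the bundle is strictly positive transversally to $\rho$ (1.4). Nakamaye's theorem produces the sections.

**Notations and conventions.**

- A *fibration* is a projective surjective morphism of normal varieties with connected fibres. A *curve in $Y$* is a morphism to $Y$ from a smooth projective curve. An *alteration* is a generically finite surjection from a projective manifold.
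- $\mathbb P(E)$ parametrizes rank one quotients. A subscript $T$ denotes base change to $T$, and a superscript $(n)$ denotes the $n$-fold fibre product.
- Metrics are written $e^{-\varphi}$, and $dd^c\varphi$ represents the first Chern class.

## §1 Proof of the main result

Paragraphs 1.1 and 1.2 collect the tools. Theorem 0.3 is proved in 1.3 and 1.4, using one proposition which is postponed to §2. The Main Theorem and its corollary follow in 1.5.

### §1.1 Norms and resultants

**1.1.1 Lemma.** *Let $\tau:Y'\to Y$ be a proper, generically finite surjection of normal varieties, and $E$ a vector bundle on $Y$. If $\tau^*E$ is semiample at every point of $\tau^{-1}(y)$, then $E$ is semiample at $y$.*

*Proof.* Fix $0\neq\xi\in E_y^*$. For a section $\sigma$ of $S^k\tau^*E$, the function $y'\mapsto\sigma(y',\xi)$ is locally constant on $\tau^{-1}(y)$. Taking powers and a general linear combination, we find $\sigma$ for which it has no zero. This $\sigma$ descends to the Stein factorization of $\tau$. Its norm is a homogeneous function on $E^*$ which does not vanish at $\xi$. ∎

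The assertion about the determinant in the next lemma goes back to Fujiwara [16].

**1.1.2 Lemma.** *If $E^*$ is semiample at $y$, then so are $\det E^*$ and $E\otimes\det E^*$.*

*Proof.* Let $n$ be the rank. For some $k$, the global sections of $S^kE^*$ have no common zero on $E_y\setminus0$. The resultant of $n$ general ones is a section of $(\det E^*)^{k^n}$ which is nonzero at $y$.

For the second assertion assume $n\geq2$, and let $\Pi$ be the kernel of $E\to\mathcal O(1)$ on $\mathbb P(E)$. Then $\det\Pi^*=\mathcal O(1)\otimes\det E^*$. Given a point of $\mathbb P(E_y)$, restrict $n-1$ general sections to $\Pi$. Their resultant is a section of $(\det\Pi^*)^{k^{n-1}}$ which is nonzero at that point. ∎

### §1.2 Preliminaries

Let $f:X\to Y$ be a fibration with $Y$ smooth, and let $\Delta\ge0$ be such that $D=K_{X/Y}+\Delta$ is $\mathbb Q$-Cartier. The family is *locally stable* if $f$ is flat, $\Delta$ contains no generic point and no codimension one singular point of a fibre, and all the fibres $(X_y,\Delta_y)$ are semi-log-canonical. It is *stable* if moreover $D$ is $f$-ample. We use the following facts [24, Chapter 4].

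**(S1)** If the family is locally stable, then $(X,\Delta+f^*H)$ is lc over any open set on which $H$ is a reduced simple normal crossing divisor. Conversely, let $t_1,\dots,t_d$ be coordinates at $y$ and $H=\operatorname{div}(t_1\cdots t_d)$. If $(X,\Delta+f^*H)$ is lc near $X_y$, the family is locally stable over a neighbourhood of $y$.

**(S2)** Local stability is preserved by base change and by fibre products. The set $Y^{\rm klt}$ of points with klt fibre is open. If it is nonempty, the total space is normal and klt.

**1.2.1 Lemma.** *Let $(X,\Delta)\to Y$ be locally stable and let $s$ be a section of $rD$. Let $X_1$ be a normal variety birational to $X$ over $Y$, and $\Sigma\subset X_1$ a prime divisor dominating a prime divisor of $Y$. Then $s$, as a rational section of $rK_{X_1/Y}$, has no pole along $\Sigma$.*

*Proof.* After shrinking $Y$, the image of $\Sigma$ is a smooth divisor $\{t=0\}$ and $K_Y$ has a generator $\eta$. By (S1), the pluricanonical form $s\otimes(\eta/t)^r$ has a pole of order at most $r$ along $\Sigma$. Since $t$ vanishes on $\Sigma$, the form $s\otimes\eta^r$ has no pole there. ∎

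Suppose that $rD$ is Cartier and is generated near $X_y$ by sections $s_1,\dots,s_n$. These are relative pluricanonical forms with poles along $r\Delta$. They define measures
$$\mu_t=\Big(\sum_j|s_j|^2\Big)^{1/r}\tag{1}$$
on the regular parts of the nearby fibres $X_t$.

**1.2.2 Lemma.** *If the family is locally stable and the masses $\mu_t(X_t)$ are bounded along some sequence $t\to y$, then $y\in Y^{\rm klt}$.*

*Proof.* Near a regular point of $X_y$ the map $f$ is a projection, and the densities of $\mu_t$ converge almost everywhere to that of $\mu_y$. By Fatou's lemma, $\mu_y$ has finite mass. As the $s_j$ have no common zero, this means that the normalization of $X_y$, with boundary $\Delta_y$ plus the conductor, is klt. In particular the conductor is zero and $X_y$ is normal. ∎

We need the basic theorems on direct images in the following form.

**1.2.3 Lemma.** *Let $(V,\Delta)$ be klt and let $q:V\to T$ be a fibration onto a projective manifold. Put $D=K_{V/T}+\Delta$, and let $P\sim_{\mathbb Q}mD$ be a Weil divisor, with $m>1$.*

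(i) *If $D$ is $q$-semiample, all the sheaves $R^iq_*\mathcal O(P)$ are torsion free.*

(ii) *Let $H$ be very ample on $T$. If $D+\delta q^*H$ is semiample for all rational $\delta>0$, then $q_*\mathcal O(P)\otimes K_T\otimes H^{\dim T+1}$ is globally generated.*

(iii) *Let $\dim T=1$, and let $\varphi$ be a singular metric on $(m-1)D$ with $dd^c\varphi\ge q^*\omega$, where $\omega$ is a smooth form. Suppose that for general $t$ the norms $\|s\|^2=\int_{V_t}|s|^2e^{-\varphi}$ are finite on $H^0(V_t,P)$. Then they define a singular hermitian metric on $q_*\mathcal O(P)$ with Griffiths curvature at least $\omega$. In particular every quotient line bundle has degree at least $\int_T\omega$.*

In (iii), as in (1), the integrand is a measure with poles along $\Delta$.

*Proof.* Take a log resolution $\pi:\widehat V\to V$, write $K_{\widehat V}+\widehat\Delta=\pi^*(K_V+\Delta)$, and put $\widehat P=\lceil\pi^*P-\widehat\Delta\rceil$. Then
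$$\widehat P\sim_{\mathbb Q}K_{\widehat V/T}+B+(m-1)\pi^*D,$$
where $B$ has simple normal crossings and coefficients in $[0,1)$. Since the pair is klt, $\widehat P\ge\lfloor\pi^*P\rfloor$ and $\pi_*\widehat P=P$. Hence $\pi_*\mathcal O(\widehat P)=\mathcal O(P)$, and the higher direct images under $\pi$ vanish by Kawamata–Viehweg.

Now (i) is Kollár's torsion freeness theorem, and (ii) follows from his vanishing theorem and Castelnuovo–Mumford regularity [23, Chapter 10]. Part (iii) is the positivity theorem of [5] and [31], applied locally on $T$ to $\widehat P-K_{\widehat V/T}$ with the metric $\pi^*\varphi+\varphi_B$. ∎

### §1.3 Semiampleness in the flat directions

In 1.3 and 1.4 we keep the hypotheses of 0.3, and write
$$\mathcal F=f_*\mathcal O(P),\qquad\mathcal F_r=f_*\mathcal O(rD).$$
The following statement is proved in §2.

**1.3.1 Proposition.** *Let $r$ be large and divisible enough.*

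(a) *$\mathcal F_r$ is a nef vector bundle. For $\lambda=\det\mathcal F_r$, there are a fibration $\rho:Y\to\overline Y$ and an ample $\mathbb Q$-divisor $\overline\lambda$ with $\lambda\sim_{\mathbb Q}\rho^*\overline\lambda$.*

(b) *$\overline Y$ is covered by open sets $\overline U$ such that $\mathcal F_r^*$ is semiample on $\rho^{-1}(\overline U)$.*

(c) *On a curve contracted by $\rho$, the bundle $\mathcal F_r$ becomes trivial after a finite cover.*

We fix such an $r\geq2$, with $rD$ Cartier and $f$-free, and with $rD\sim kP$ for an integer $k$. Then $rD$ is the pullback of $\mathcal O(1)$ under a morphism $X\to\mathbb P(\mathcal F_r)$. Since $\mathcal F_r$ is nef,
$$D+\delta f^*H\ \text{ is semiample for $H$ ample and $\delta>0$ rational.}\tag{2}$$

The next lemma follows Fujino's argument [14]; compare [20].

**1.3.2 Lemma.** *$\mathcal F$ is a nef vector bundle, and its formation commutes with base change.*

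*Proof.* The sheaf $\mathcal O(P)$ is Cohen–Macaulay [25, 5.25]. So it is flat over $Y$, with Cohen–Macaulay restrictions to the fibres. It is invertible where $f$ is smooth. Consequently, if a curve $T$ meets $Y^{\rm klt}$, its pullback to $X_T$ is the sheaf of a Weil divisor $P_T\sim_{\mathbb Q}mD_T$. Likewise, its $n$-fold exterior tensor product is the sheaf of a Weil divisor $P^{(n)}\sim_{\mathbb Q}mD^{(n)}$ on $X^{(n)}$.

By 1.2.3(i), all the higher direct images of $\mathcal O(P_T)$ are locally free. So $h^0(X_t,\mathcal O(P)|_{X_t})$ is constant along $T$. Any point can be joined to a general point by a curve, and Grauert's theorem gives local freeness and base change.

By the Künneth formula, $f^{(n)}_*\mathcal O(P^{(n)})=\mathcal F^{\otimes n}$. By (S2), (2) and 1.2.3(ii), the bundles $\mathcal F^{\otimes n}\otimes K_Y\otimes H^{\dim Y+1}$ are globally generated for all $n$ and a fixed very ample $H$. Hence $\mathcal F$ is nef. ∎

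We assume from now on that $\mathcal F\neq0$.

**1.3.3 Proposition.** *The line bundle $\mathcal O_{\mathbb P(\mathcal F)}(1)$ is semiample over $\overline Y$.*

*Proof.* The rule $s\mapsto s^k$ defines a morphism from the total space of $\mathcal F$ to that of $\mathcal F_r$, homogeneous of degree $k$. We claim that it sends nonzero vectors to nonzero vectors. By 1.3.2, a nonzero vector over $y$ is a nonzero section of $\mathcal O(P)|_{X_y}$. This sheaf has no embedded points, so the section is nonzero at a generic point of $X_y$. As $X_y$ is reduced, so is its $k$-th power.

Pulling back homogeneous functions and using 1.3.1(b), we see that $\mathcal F^*$ is semiample on each $\rho^{-1}(\overline U)$. By 1.1.2, so are $\det\mathcal F^*$ and $\mathcal F\otimes\det\mathcal F^*$.

Take a section of a power of $\det\mathcal F^*$ over $\rho^{-1}(\overline U)$ which is nonzero at some point of a given fibre of $\rho$. Since $\mathcal F$ is nef, on each curve in this fibre the section either vanishes identically or has no zero. The fibre is connected, so the section has no zero on it. Thus a power of $\det\mathcal F^*$ is trivial locally over $\overline Y$, and the proposition follows. ∎

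We obtain a projective variety $Q$ over $\overline Y$, a fibration $\beta:\mathbb P(\mathcal F)\to Q$, and a $\mathbb Q$-Cartier divisor $\Lambda$ on $Q$, with
$$\mathcal O(1)\sim_{\mathbb Q}\beta^*\Lambda,\qquad\Lambda\text{ nef},\qquad\Lambda+a\overline\lambda\text{ ample for some }a>0.\tag{3}$$
It remains to remove the term $a\overline\lambda$ over the klt locus.

### §1.4 Proof of Theorem 0.3

#### §1.4.A The fibres do not degenerate in the flat directions

The flatness argument below is of the kind used by Cao and Păun [9].

**1.4.1 Proposition.** *$Y^{\rm klt}$ is a union of fibres of $\rho$.*

*Proof.* The fibres of $\rho$ are connected. So it suffices to show that a contracted curve $T$ which meets $Y^{\rm klt}$ lies in it. By 1.3.1(c) we may assume that $\mathcal F_r|_T$ has a global frame $s_1,\dots,s_n$. Then
$$\varphi=\frac{r-1}r\log\sum_j|s_j|^2$$
is a smooth semipositive metric on $(r-1)D_T$.

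By 1.2.3(iii), the $L^2$ metric $h$ on the trivial bundle $\mathcal F_r|_T$ is semipositively curved. For each nonzero constant dual vector $\xi$, the function $\log|\xi|_{h^*}$ is therefore subharmonic on the compact curve $T$, hence constant. So $h$ is constant. For almost every $t$,
$$\mu_t(X_t)=\sum_j\int_{X_t}|s_j|^2e^{-\varphi}=\sum_j\|s_j\|_h^2,$$
and the right hand side is independent of $t$. By 1.2.2, all the fibres over $T$ are klt. ∎

#### §1.4.B Strict positivity in the other directions

We use the determinant construction of Esnault and Viehweg [11].

**1.4.2 Proposition.** *There is $\varepsilon>0$ such that, for every curve $T$ meeting $Y^{\rm klt}$ and every quotient line bundle $\mathcal L$ of $\mathcal F|_T$,*
$$\deg\mathcal L\ \ge\ \varepsilon\deg\lambda|_T.$$

*Proof.* Let $n$ be the rank of $\mathcal F_r$. The inclusion $\lambda\subset\mathcal F_r^{\otimes n}$ gives a section $\theta$ of $rD^{(n)}-f^{(n)*}\lambda$. In a local frame it is $\det(s_i(x_j))$.

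For $t\in Y^{\rm klt}$ the fibre $X_t$ is integral, so $\theta$ does not vanish identically on $X_t^n$. Its log canonical threshold with respect to the klt pair $(X_t^n,\Delta_t^{(n)})$ is thus positive. It takes finitely many values, as one sees by stratifying $Y^{\rm klt}$ and taking simultaneous log resolutions. Choose $c>0$ smaller than all these values and than $(m-1)/r$.

Consider $q:X_T^{(n)}\to T$. Fix a smooth metric $\varphi_\lambda$ on $\lambda|_T$ and a Kähler form $\omega_T$. By (2), for each $\delta>0$ there is a smooth metric $\varphi_\delta$ on $D_T^{(n)}$ with $dd^c\varphi_\delta\ge-\delta q^*\omega_T$. Then
$$\varphi=c\log|\theta|^2+c\,\varphi_\lambda+(m-1-cr)\varphi_\delta$$
is a metric on $(m-1)D^{(n)}_T$, and
$$dd^c\varphi\ge q^*\big(c\,dd^c\varphi_\lambda-m\delta\,\omega_T\big).$$
By the choice of $c$, the $L^2$ norms on the general fibre are finite. Apply 1.2.3(iii) to the quotient $\mathcal L^n$ of $q_*\mathcal O(P_T^{(n)})=\mathcal F^{\otimes n}|_T$, and let $\delta\to0$. This gives the assertion with $\varepsilon=c/n$. ∎

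#### §1.4.C End of the proof

Let $y\in Y^{\rm klt}$, and let $p\in Q$ lie over $\rho(y)$. An irreducible curve $C\subset Q$ through $p$ is dominated by a curve $T$ in $\mathbb P(\mathcal F)$. The image of $T$ in $Y$ meets $\rho^{-1}(\rho(y))$, which lies in $Y^{\rm klt}$ by 1.4.1. So 1.4.2 gives $\Lambda\cdot C\ge\varepsilon\,\overline\lambda\cdot C$, and therefore
$$(1+a/\varepsilon)\,\Lambda\cdot C\ \ge\ (\Lambda+a\overline\lambda)\cdot C.$$

By (3), the nef divisor $\Lambda$ has positive Seshadri constant at $p$. Hence $\Lambda^{\dim V}\cdot V>0$ for every subvariety $V$ through $p$ [27, 5.1.9]. Nakamaye's theorem, valid on singular projective varieties by [7], says that the augmented base locus of a nef divisor is the union of the subvarieties on which it has volume zero. So $p$ is not in the augmented base locus of $\Lambda$, and in particular not in its stable base locus. Pulling back by $\beta$ shows that $\mathcal F$ is semiample at $y$.

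For the last assertion of 0.3, take $P=rD$ and pull back by $X\to\mathbb P(\mathcal F_r)$. ∎

### §1.5 Proof of the Main Theorem

We return to the notation of 0.1, with $P=mK_{X/Y}+L$ and $\mathcal F=f_*\mathcal O(P)$. By the invariance of twisted plurigenera [32], [30], the sheaf $\mathcal F$ is locally free and commutes with base change over $Y_0$.

Fix $y\in Y_0$. Choose a general smooth $G\in|\ell L|$ as in b), which is also smooth over a neighbourhood $U\subset Y_0$ of $y$. Put $\Delta=\frac1{m\ell}G$. We compute all relative canonical divisors with one rational relative volume form. Representing $L$ by a divisor, we have $\ell L=G+\operatorname{div}u$ for a rational function $u$, and
$$P=m(K_{X/Y}+\Delta)+\tfrac1\ell\operatorname{div}u.$$

#### §1.5.A A locally stable model

By semistable reduction [1], [2], there are an alteration $\tau:Y'\to Y$ and a smooth projective model $X'$ dominating the main component of $X\times_YY'$, such that $(X',\Delta')\to Y'$ is locally stable. Here $\Delta'$ is the strict transform of the horizontal part of $\Delta$.

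By b) and [17], a minimal model program over $Y'$ ends with a klt pair $(X^\sharp,\Delta^\sharp)$ for which $D^\sharp=K_{X^\sharp/Y'}+\Delta^\sharp$ is relatively semiample. Adding a divisor pulled back from $Y'$ does not change the steps of this program. So $f^\sharp:(X^\sharp,\Delta^\sharp)\to Y'$ is locally stable by (S1).

Since $(X,\Delta)$ is terminal, the program contracts all the horizontal divisors of $X'$ which are exceptional over $X$. Therefore
$$P^\sharp=mD^\sharp+\tfrac1\ell\operatorname{div}u$$
has integral horizontal coefficients.

We can make its vertical coefficients integral too. Outside a proper closed subset of $Y'$, the function $u$ is a unit at the generic points of all the fibres. Blow up $Y'$ so that this subset becomes a simple normal crossing divisor, and take a Kawamata covering with ramification divisible by $\ell$ along it. As the fibres are reduced, this multiplies the vertical coefficients of $\operatorname{div}u$ by the ramification indices. We make these base changes and keep the same notation.

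Theorem 0.3 now applies to $\mathcal F^\sharp=f^\sharp_*\mathcal O(P^\sharp)$.

#### §1.5.B Comparison of the direct images

We regard sections as rational functions. The sheaves $\mathcal F^\sharp$ and $\tau^*\mathcal F$ have the same generic stalk, because the generic fibre of $(X^\sharp,\Delta^\sharp)$ is a minimal model of that of $(X,\Delta)\times_YY'$.

If $s$ is a local section of $\mathcal F^\sharp$, a power of $s^\ell u$ is a section of a multiple of $D^\sharp$. By 1.2.1, on any normal model $X_1$ we have
$$\operatorname{div}s+mK_{X_1/Y'}+\tfrac1\ell\operatorname{div}u\ \ge\ 0\tag{4}$$
along every prime divisor which dominates a divisor of $Y'$.

First let $U'=\tau^{-1}(U)$ and $W=X\times_YU'$. The family $(W,\Delta_W)\to U'$ is log smooth, hence locally stable. Apply (4) with $X_1=W$, and then with the roles of $W$ and $X^\sharp$ exchanged. We obtain
$$\mathcal F^\sharp=\tau^*\mathcal F\quad\text{on }U'.\tag{5}$$

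In the same way, sections of $rD^\sharp$ over open subsets of $U'$ are sections of $r(K_{W/U'}+\Delta_W)$. For general $t$, the mass of the measure (1) on $X_t^\sharp$ can thus be computed on $W_t$. It is locally bounded in $t\in U'$, since $(W,\Delta_W)$ is log smooth over $U'$ with coefficients less than one. By 1.2.2, all the fibres of $f^\sharp$ over $U'$ are klt. So $\mathcal F^\sharp$ is semiample at every point of $U'$.

Next we prove a form of Viehweg's base change inclusion [33]. Choose an open set $Y_1\subset Y$, with complement of codimension at least two, over which $f$ is flat, $\tau$ is finite and $\mathcal F$ is locally free. Then $V=X\times_Y\tau^{-1}(Y_1)$ is an integral local complete intersection. Let $X_1$ be its normalization and $\pi:X_1\to X$ the projection. We have
$$K_{X_1/Y'}=\pi^*K_{X/Y}-C,$$
where the conductor $C$ is effective and vertical. Now (4), together with the equality of the generic stalks, gives
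$$\operatorname{div}s+\pi^*P\ \ge\ mC\ \ge\ C.$$
The conductor ideal is contained in $\mathcal O_V$, so $s$ is a section of the pullback of $P$ to $V$. By flat base change, $\mathcal F^\sharp\subset\tau^*\mathcal F$ over $Y_1$.

Together with (5), this shows that the bundle $\tau^*\mathcal F$ on $\tau^{-1}(Y_1\cup U)$ is semiample at every point over $y$. By 1.1.1, $\mathcal F|_{Y_1\cup U}$ is semiample at $y$. The sections extend to $Y$ as sections of the reflexive symmetric powers. The Main Theorem is proved. ∎

#### §1.5.C Proof of Corollary 0.2

(i) By flattening and resolution, there is a smooth birational model $f_1:X_1\to Y_1$ of $f$, unchanged over $Y_0$, such that every divisor whose image in $Y_1$ has codimension at least two is exceptional over $X$. Apply 0.1 to $f_1$ and the pullback of $L$. We obtain finitely many sections $\sigma_j$ of one reflexive symmetric power, of degree $k$, with no common zero on $\mathbb P(\mathcal F|_{Y_0})$.

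They induce sections $u_j$ of $k(mK_{X_1/Y_1}+L)$, regular away from divisors which are exceptional over $X$. Since $K_{Y_1/Y}\ge0$, the $u_j$ define sections of $kP$ on $X$.

Over $Y_0$ we have $u_j(x)=\sigma_j(\mathrm{ev}_x)$, where $\mathrm{ev}_x\in\mathcal F^*_{f(x)}$ is evaluation in a local frame of $P$. On the other hand,
$$e^{\varphi_m(x)}=\sup\Big\{|\mathrm{ev}_x(s)|^2:\ \int_{X_{f(x)}}|s|^{2/m}e^{-\varphi_L/m}\le1\Big\}.$$
The integral is continuous on the total space of $\mathcal F|_{Y_0}$ and positive off the zero section. So $e^{\varphi_m}$ and $(\sum|u_j|^2)^{1/k}$ are both locally comparable to $|\mathrm{ev}_x|^2$.

(ii) Apply (i) to the multiples of $P$. The opposite inclusion of base loci is trivial.

(iii) The algebra $\bigoplus_jf_*\mathcal O(jP)$ is finitely generated by [8]. For a suitable $j_0$, its Proj embeds in $\mathbb P(f_*\mathcal O(j_0P))$, where $\mathcal O(1)$ is semiample by 0.1. So a Veronese subring of the domain $\bigoplus_kH^0(X,kP)$ is finitely generated, and hence so is the whole ring. ∎

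## §2 Comparison with stable families

We now prove 1.3.1. From §1 we use only (S1), (S2), 1.1.1 and 1.2.1. The two external inputs are the following.

**Theorem A** ([4, Theorem 1.5]). *Let $h:(X,\Delta)\to Z$ be a fibration of projective varieties, with $(X,\Delta)$ lc, $\Delta\ge0$ and $K_X+\Delta\sim_{\mathbb Q}h^*N$. On every sufficiently high resolution $\nu:\widetilde Z\to Z$ we have*
$$\nu^*N\sim_{\mathbb Q}K_{\widetilde Z}+B+M$$
*with $M$ semiample. Here $B$ is the discriminant: its coefficient along a prime divisor is one minus the log canonical threshold of the pullback of that divisor, computed on a crepant model over its generic point.*

**Theorem B** ([24], [26], [15], [29]). *Let $(Z_U,\Gamma_U)\to U$ be a stable family over a dense open subset of a projective manifold $Y$. There are an alteration $\tau:Y'\to Y$, a morphism $\psi:Y'\to S$ to a normal projective variety, and a stable family $g_S:(Z_S,\Gamma_S)\to S$, such that the two families have isomorphic pullbacks to $\tau^{-1}(U)$. Moreover, for $r$ large and divisible,*
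$$\mathcal E_r=g_{S*}\mathcal O\big(r(K_{Z_S/S}+\Gamma_S)\big)$$
*is a nef vector bundle with ample determinant, and it commutes with base change.*

One takes for $S$ a component of a finite normal cover of the proper moduli stack of stable pairs. Nefness is proved in [15]. The determinant is ample for large $r$ because its leading term in $r$ is the CM class, which is ample by [29, Theorem 1.2].

### §2.1 The relative canonical model

Let $X\xrightarrow{h}Z\xrightarrow{g}Y$ be the relative ample model of $D$. Thus $D\sim_{\mathbb Q}h^*A$ with $A$ ample over $Y$, and $\mathcal F_r=g_*\mathcal O(rA)$ for divisible $r$.

**2.1.1 Lemma.** *For each $y\in Y$ there is $\Gamma\ge0$ on $Z$ such that $K_{Z/Y}+\Gamma\sim_{\mathbb Q}A$ and $(Z,\Gamma)\to Y$ is stable over a neighbourhood $U$ of $y$.*

*Proof.* Let $H$ be a divisor given near $y$ by the product of a system of coordinates. Apply Theorem A with $N=A+g^*K_Y$, choosing $\nu$ so that the supports of $B$ and $\nu^*g^*H$ together have simple normal crossings.

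The discriminant of $(X,\Delta+f^*H)$ is $B+\nu^*g^*H$. By (S1), its coefficients are at most one over a neighbourhood of $y$. Let $M_0$ be $1/j$ times a general member of $|jM|$, with $j$ large and divisible, and put $\Gamma=\nu_*(B+M_0)$. This divisor is effective because $\Delta$ is. We have $K_{Z/Y}+\Gamma\sim_{\mathbb Q}A$ and
$$K_{\widetilde Z}+B+M_0=\nu^*(K_Z+\Gamma).$$
By Bertini's theorem, $(Z,\Gamma+g^*H)$ is lc near $Z_y$. We conclude by (S1). ∎

Since $y$ is arbitrary, $g$ is flat with reduced $S_2$ fibres. In particular, for $r$ large and divisible, $g_*\mathcal O(rA)$ is locally free and commutes with base change.

We cover $Y$ by finitely many of the sets $U$, and apply Theorem B to each of them. We take $r$ large and divisible enough for all these data at once.

### §2.2 Extension of sections

Fix one of the sets $U$, with its data $\Gamma,\tau,\psi$. The next lemma is a sheaf version of the principle of Wang and Xu [35] that stable limits minimize degrees. Hattori [19] has used this principle together with [29] in Kodaira dimension one.

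**2.2.1 Lemma.** *The isomorphism $\psi^*\mathcal E_r\simeq\tau^*\mathcal F_r$ over $\tau^{-1}(U)$ extends to an injection $\psi^*\mathcal E_r\to\tau^*\mathcal F_r$ on $Y'$.*

*Proof.* We may take $A=K_{Z/Y}+\Gamma$. The variety $Z'=Z\times_YY'$ is normal, since it is flat over $Y'$ with reduced $S_2$ fibres and normal generic fibre. The same holds for $Z_S\times_SY'$. Moreover, $\tau^*\mathcal F_r$ is the direct image of the pullback $rA'$ of $rA$ to $Z'$.

A local section $s$ of $\psi^*\mathcal E_r$ is a log pluricanonical form on the stable family $Z_S\times_SY'$, which has the same generic fibre as $Z'$. So $s$ is a rational section of $rA'$ without horizontal poles.

Let $\Sigma\subset Z'$ be a vertical prime divisor. By flatness it dominates a divisor of $Y'$. By 1.2.1, $s$ is regular along $\Sigma$ as a section of $rK_{Z'/Y'}$. As the fibres are reduced, the generic point of $\Sigma$ maps into the smooth locus of $g$. There the relative canonical bundle commutes with base change, and $\mathcal O(rK_{Z/Y})\subset\mathcal O(rA)$ because $\Gamma\ge0$. So $s$ is regular along $\Sigma$ as a section of $rA'$. ∎

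*Proof of 1.3.1.* Taking determinants in 2.2.1 gives
$$\tau^*\lambda\sim\psi^*\det\mathcal E_r+R,\tag{6}$$
where $R\ge0$ is the degeneracy divisor of the injection. It is disjoint from $\tau^{-1}(U)$.

(a) A curve meeting $U$ lifts to $Y'$ after a finite cover. There $\tau^*\mathcal F_r$ contains the nef bundle $\psi^*\mathcal E_r$ as a subsheaf of full rank, so it is nef. Next, (6) and 1.1.1 show that $\lambda$ is semiample at every point of $U$. The sets $U$ cover $Y$, so $\mathcal F_r$ is nef and $\lambda$ is semiample. Let $\rho$ be the associated fibration.

(b) Let $y\in U$ and $\Phi=\rho^{-1}(\rho(y))$. We claim that $R$ is disjoint from $\tau^{-1}(\Phi)$. If an irreducible curve $C\subset\tau^{-1}(\Phi)$ is not contained in $R$, then both terms on the right of
$$0=\psi^*\det\mathcal E_r\cdot C+R\cdot C\tag{7}$$
are nonnegative, so $C$ misses $R$. Hence each connected component of $\tau^{-1}(\Phi)$ is either contained in $R$ or disjoint from it.

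The finite part of the Stein factorization of $\tau$ is open and closed, because $Y$ is normal. So each of these components maps onto the connected set $\Phi$. It then contains a point over $y$, which is not in $R$. This proves the claim.

By properness, $R$ misses $W=(\rho\tau)^{-1}(\overline U)$ for an affine neighbourhood $\overline U$ of $\rho(y)$. Thus $\tau^*\mathcal F_r=\psi^*\mathcal E_r$ on $W$. Since $\det\mathcal E_r$ is ample, (6) shows that $\psi$ contracts every curve in $W$ which is contracted by $\rho\tau$. So $\psi|_W$ factors through the Stein factorization of $W\to\overline U$, which is affine. It follows that $\tau^*\mathcal F_r^*$ is globally generated on $W$. By 1.1.1, $\mathcal F_r^*$ is semiample on $\rho^{-1}(\overline U)$.

(c) A curve in $\Phi$ lifts to $\tau^{-1}(\Phi)$ after a finite cover. The lift is contracted by $\psi$, so $\tau^*\mathcal F_r=\psi^*\mathcal E_r$ is trivial on it. ∎
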